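\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{obse}[theo]{Observation}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\pf}[1]{\medskip\noindent\emph{Proof#1:}}
\newcommand{\done}{\hfill$\Box$\medskip}

\title{Narrowing the Gap in the Neighborhood Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D(n)$ be the least maximum degree of an $n$-uniform hypergraph on which Maker wins the Maker/Breaker game. Gebauer refuted Beck's Neighborhood Conjecture, and Gebauer, Szab\'o and Tardos refined her construction to $D(n)\le(1+O(n^{-1/2}))\frac{2^n}{\e n}$. We give a short construction that reduces the error term to $O(\frac{\log n}{n})$.

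Our main result limits every counterexample: $D(n)>2^{\sqrt n/4}$ for large $n$. The previous lower bound was linear. We also show that Breaker wins at maximum degree $2^{n/6}$ if there are at most $2^{2^{n/7}}$ hyperedges. Whether $D(n)$ is exponential remains open.
\end{abstract}

\section{Introduction}

Let $\cF$ be a finite hypergraph that is \emph{$n$-uniform}, meaning that each hyperedge has $n$ vertices. In the Maker/Breaker game on $\cF$ the two players alternately take one unclaimed vertex until none is left, and Maker starts. Maker's aim is to own an entire hyperedge, and Breaker's aim is to own a vertex of every hyperedge. The \emph{degree} of a vertex counts the hyperedges through it. The \emph{neighborhood size} of a hyperedge counts the other hyperedges that meet it. We write $D(n)$ for the least maximum degree of an $n$-uniform hypergraph on which Maker has a winning strategy.

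Erd\H{o}s and Selfridge \cite{ES} proved that Maker needs at least $2^{n-1}$ hyperedges. With the Lov\'asz Local Lemma in mind, Beck asked whether this global count can be replaced by a local one.

\medskip\noindent
\textbf{Neighborhood Conjecture} (\cite{B}, Open Problem 9.1(a)). Breaker wins on every $n$-uniform hypergraph whose neighborhood sizes are all below $2^{n-1}$.
\medskip

Gebauer \cite{G08,G12} showed that this is false. Taking paths in a binary tree as hyperedges, she found Maker's wins with maximum neighborhood size $3\cdot2^{n-3}$, and, for $n$ a large power of 2, with maximum degree $\frac{2^{n-1}}{n}$. The best counterexamples so far are due to Gebauer, Szab\'o and Tardos \cite{GST}, who lowered these two quantities to $\frac{2^{n-1}}{\e}$ and $\frac{2^n}{\e n}$, each up to a factor $1+O(n^{-1/2})$. Our first theorem sharpens both bounds.

\begin{theo}\label{theo:maker}
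There is an $n$-uniform hypergraph with maximum degree at most $\bigl(1+O(\frac{\log n}{n})\bigr)\frac{2^n}{\e n}$ and maximum neighborhood size at most $\bigl(1+O(\frac{\log n}{n})\bigr)\frac{2^{n-1}}{\e}$ on which Maker wins.
\end{theo}

The gain is in the error term only. The underlying trees leave little room for more, since they are now optimal up to the logarithm in that term (Remark \ref{rem:sat}). The proof needs no differential equation, in contrast to the approach of \cite{GST}.

The much larger gap is on Breaker's side. Beck \cite[Open Problem 9.1(b)--(d)]{B} asks whether Breaker wins when the maximum degree is at most
\begin{itemize}
\item[(i)] $2^{n-c}/n$, for some constant $c$;
\item[(ii)] $2^n/n^c$, for some constant $c$;
\item[(iii)] $c^n$, for some constant $c>1$.
\end{itemize}
Determining $D(n)$ is also Problem 8.3 in Krivelevich's survey \cite{Kr}; see \cite{GST,Kn} for further discussion. The best earlier lower bound known to us is $D(n)>n/2$, which comes from Hall's theorem and a pairing strategy. Our main result replaces it by a stretched exponential.

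\begin{theo}\label{theo:main}
If $n$ is sufficiently large, then Breaker wins on every $n$-uniform hypergraph with maximum degree at most $2^{\sqrt n/4}$.
\end{theo}

No assumption is made on the size of the board or on how hyperedges intersect. The same bound on the neighborhood sizes also suffices, with 1 subtracted, because a hyperedge through a vertex of degree $\Delta$ meets at least $\Delta-1$ others.

The closest earlier work is that of Chen, Chen and Yang \cite{CCY} on the degree game. In our language, they show that at fixed maximum degree $\Delta$ Breaker can secure about $n/(\Delta+1)$ vertices of every hyperedge. They derandomize a random strategy by keeping a vector of risks inside Shearer's region, and we take this device from them. Their random strategy serves one of the hyperedges Maker has just touched, so it gives nothing once $\Delta\ge n$. Our contribution is a different random strategy, in which a hyperedge is protected by Breaker's replies to moves in the hyperedges \emph{around} it.

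We have not been able to settle (iii) in general. We can do so on boards of up to doubly exponential size.

\begin{theo}\label{theo:size}
If $n$ is sufficiently large, then Breaker wins on every $n$-uniform hypergraph with maximum degree at most $2^{n/6}$ and at most $2^{2^{n/7}}$ hyperedges.
\end{theo}

The proof adapts Beck's decomposition into a big game and a small game \cite{B91,B}, which he used to obtain results of this type under a bound on the number of hyperedges.

We close the introduction with some notation. The symbols $\log$ and $\ln$ stand for logarithms to the bases 2 and $\e$. A \emph{round} is a move of Maker together with Breaker's reply, if there is one. In a \emph{binary tree} every node has two children or none. Following \cite{GST}, a \emph{$(k,d)$-tree} is a binary tree in which every leaf has depth at least $k$, and every node has at most $d$ leaves among its descendants at distance at most $k$.

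\section{A Sharper Counterexample}

\pf{ of Theorem \ref{theo:maker}}
The passage from trees to games is that of \cite{G08,GST}. Take a $(k,d)$-tree with $k=n-2$, and attach two copies of it to a new root. For each leaf, let the last $n$ nodes on the path from the root to that leaf form a hyperedge.

Maker claims the root and then walks down, always choosing a child whose subtree contains no vertex of Breaker. One move of Breaker spoils at most one of the two subtrees, so Maker reaches a leaf and wins.

A hyperedge containing both a node $x$ and its parent ends at a leaf at distance at most $k$ below $x$. So there are at most $d$ such hyperedges for each $x$. Hence all degrees are at most $2d$. If a hyperedge $g\ne f$ meets $f$, then their lowest common node is one of the $n-1$ non-leaf nodes of $f$, and $g$ continues to the child that is not in $f$. Hence all neighborhood sizes are at most $(n-1)d$. The theorem therefore reduces to the next lemma.

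\begin{lemm}\label{lemm:tree}
For large $k$ there is a $(k,d)$-tree with $d\le\bigl(1+O(\frac{\log k}{k})\bigr)\frac{2^{k+1}}{\e k}$.
\end{lemm}
\done

\pf{ of Lemma \ref{lemm:tree}}
We work with Doerr's European tenure game \cite{Do}, whose equivalence with $(k,d)$-trees is shown in \cite{GST}. A \emph{profile} consists of $d$ tokens, each with an \emph{age} in $\{0,\dots,k\}$. A profile with no token of age $k$ may be \emph{split} into two \emph{children} as follows. Divide the tokens into two parts, increase every age by 1, and fill each part up to $d$ tokens with new tokens of age 0. Inductively, call a profile \emph{good} if it has a token of age $k$ or can be split into two good children.

Suppose that the profile with all ages 0 is good. The splits witnessing this form a finite binary tree, in which each token travels down a single path. Choose a token of age $k$ at every leaf. It has visited the $k$ nearest ancestors of that leaf, and different leaves have different tokens. As each node holds only $d$ tokens, we have a $(k,d)$-tree.

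We now fix the parameters. Let
\[
m=\lceil2\log k\rceil,\qquad \ell=k-m,\qquad \gamma=2+2^{-m},\qquad s_a(\alpha)=\sum_{j=0}^{a-1}\alpha^j,
\]
and let $d$ be the least integer with
\begin{equation}\label{eq:d}
d>2^m+2^m\max_{1\le\alpha\le2}(\gamma-\alpha)s_\ell(\alpha).
\end{equation}
For $j\ge1$ the function $(\gamma-\alpha)\alpha^j$ is largest at $\alpha=\frac{\gamma j}{j+1}$, and so is at most $\frac{\gamma^{j+1}}{\e j}$. Also $(\gamma/2)^k=1+O(1/k)$. The maximum in \eqref{eq:d} is therefore at most
\[
\gamma+\frac{1+O(1/k)}{\e}\sum_{j=1}^{\ell-1}\frac{2^{j+1}}{j}=(1+O(1/k))\frac{2^{\ell+1}}{\e\ell},
\]
and $d$ obeys the bound in the lemma.

Call a token \emph{young} if its age is below $\ell$, and \emph{old} otherwise. For $1\le\alpha\le2$, give a token of age $a$ the \emph{$\alpha$-weight}
\[
w_\alpha(a)=\begin{cases}2^{-m}s_a(\alpha)/s_\ell(\alpha)&\text{if }a\le\ell,\\ 2^{a-k}&\text{if }a\ge\ell.\end{cases}
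\]
The $\alpha$-weight of a profile is the sum over its tokens. Exponential weights with a base below 2 are a familiar tool for the opposing player in this game. Here we let the base increase during play.

\begin{prop}\label{prop:weight}
A profile is good if its $\alpha$-weight is at least $1$ for some $\alpha\in[1,2]$.
\end{prop}

Split the profile with all ages 0 as evenly as possible. Each child has 1-weight at least $\lfloor d/2\rfloor2^{-m}/\ell$. This exceeds 1 for large $k$, since \eqref{eq:d} with $\alpha=3/2$ shows that $d$ is exponential in $k$. So Proposition \ref{prop:weight} yields the lemma. \done

We will use the following fact twice. If some powers of 2, none larger than $2^i$, have sum at least $2^i$, then some of them have sum exactly $2^i$. To find these, add the terms in decreasing order.

\begin{obse}\label{obse:dyadic}
A profile is good if the sum of $2^{a-k}$ over its tokens, where $a$ denotes the age, is at least $1$.
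\end{obse}
\pf{}
We show by downward induction on $j$ that a profile is good if the tokens of age at least $j$ alone contribute at least 1. This is clear if there is a token of age $k$, and in particular if $j=k$. Otherwise these tokens can be divided into two parts contributing at least $\frac12$ each. In both resulting children the tokens of age at least $j+1$ contribute at least 1. \done

\pf{ of Proposition \ref{prop:weight}}
Suppose not, and choose a counterexample $(X,\alpha)$ with $\alpha$ as large as possible. This can be done because there are finitely many profiles and the weights are continuous in $\alpha$. Since $w_2(a)\le2^{a-k}$, Observation \ref{obse:dyadic} gives $\alpha<2$. By continuity and the choice of $\alpha$, every profile of $\alpha$-weight strictly greater than 1 is good.

The profile $X$ has no token of age $k$. By Observation \ref{obse:dyadic} it has fewer than $2^m$ old tokens. Call $w_\alpha(a+1)$ the \emph{value} of a token of age $a$. When $X$ is split, the $\alpha$-weight of a child is the total value of the corresponding part, because $w_\alpha(0)=0$.

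An old token has value $2w_\alpha(a)\ge\alpha w_\alpha(a)$. A young token has value $\alpha w_\alpha(a)+2^{-m}/s_\ell(\alpha)$, and this is at most $2^{-m}$. By \eqref{eq:d} the total value in $X$ is at least
\[
\alpha+\frac{(d-2^m)2^{-m}}{s_\ell(\alpha)}>\gamma=2+2^{-m}.
\]
We choose the first part of the split according to two cases.
\begin{itemize}
\item[\textbf{Case (a)}:] The old tokens have total value at least 1. Take old tokens of total value exactly 1. The resulting child is good by Observation \ref{obse:dyadic}.
\item[\textbf{Case (b)}:] The old tokens have total value less than 1. Take all of them, and add young tokens one at a time until the total value exceeds 1. It is then at most $1+2^{-m}$, and the resulting child is good.
\end{itemize}
In both cases the remaining tokens have total value greater than 1, so the second child is good as well. Thus $X$ is good, a contradiction. \done

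\begin{rem}\label{rem:sat}
Let $\sigma(k)$ be the largest $s$ such that every CNF formula with exactly $k$ distinct literals per clause, and each variable in at most $s$ clauses, is satisfiable. It is shown in \cite{GST} that $\lfloor\frac{2^{k+1}}{\e(k+1)}\rfloor\le\sigma(k)<d$ whenever a $(k,d)$-tree exists. So Lemma \ref{lemm:tree} is optimal up to the logarithm. It also gives $\sigma(k)=\bigl(\frac2\e+O(\frac{\log k}{k})\bigr)\frac{2^k}{k}$, improving the error term $O(k^{-1/2})$ of \cite{GST}.
\end{rem}

\section{Hypergraphs of small maximum degree are Breaker's wins}

We derive Theorem \ref{theo:main} from a statement that also counts Breaker's vertices. Throughout, $0^0=1$.

\begin{prop}\label{prop:count}
Let $\cF$ be $n$-uniform with maximum degree at most $\Delta$, where $4\le4\Delta\le2^{n/2}$. Put $\varepsilon=(4\Delta)^{2/n}-1$ and let $0<\theta\le1$. Breaker can ensure that, for every hyperedge, the number $b$ of its vertices that he owns at the end satisfies
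\begin{equation}\label{eq:count}
(1-\theta)^b\exp\Bigl(\theta\,\frac{n-2b}{4\varepsilon n}\Bigr)<\e\,(n\Delta)^3.
\end{equation}
\end{prop}

\pf{ of Theorem \ref{theo:main}}
Take $\Delta=2^{\sqrt n/4}$ and $\theta=1$. Then $\varepsilon=(1+o(1))\frac{\ln2}{2\sqrt n}$. If some hyperedge has $b=0$, then \eqref{eq:count} gives $\frac1{4\varepsilon}<1+3\ln(n\Delta)$, that is,
\[
(1+o(1))\frac{\sqrt n}{2\ln2}<(1+o(1))\frac{3\ln2}{4}\sqrt n.
\]
The two constants are $0.72\ldots$ and $0.51\ldots$, so this fails for large $n$. \done

\subsection{General Facts}

Let $G$ be a graph on a finite set $E$, and write $N[f]$ for the set consisting of $f$ and its neighbors. For $z\in[0,\infty)^E$ and $S\subseteq E$ let
\[
Q_S(z)=\sum_{\substack{I\subseteq S\\ I\text{ independent}}}\ \prod_{f\in I}(-z_f).
\]
We call $z$ \emph{admissible} if $Q_S(z)>0$ for all $S\subseteq E$. These vectors form Shearer's region \cite{Sh,SS}.

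Parts (a) and (b) of the next lemma are classical. Part (c) is the averaging lemma of Chen, Chen and Yang \cite{CCY}, who state it for uniform distributions. The same region was used earlier by Harvey, Srivastava and Vondr\'ak \cite{HSV} to fix the variables of a Local Lemma instance one at a time. We include the proof for completeness.

\begin{lemm}\label{lemm:shearer}
\begin{itemize}
\item[(a)] If $z$ is admissible, then $z_f<1$ for all $f$.
\item[(b)] If $\kappa>1$ and $|N[f]|\le\kappa$ for all $f$, then the vector with all entries $\frac1{\e\kappa}$ is admissible.
\item[(c)] Let $z$ be admissible and let $K$ be a clique. Let $z'$ be a random vector in $[0,\infty)^E$, taking finitely many values, with $z'_f=z_f$ for $f\notin K$ and $\mathbb{E}\,z'_f\le z_f$ for $f\in K$. Then $z'$ is admissible with positive probability.
\end{itemize}
\end{lemm}

\pf{}
For (a) take $S=\{f\}$. An independent set meets a clique $K$ at most once, so
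\begin{equation}\label{eq:rec}
Q_S(z)=Q_{S\setminus K}(z)-\sum_{f\in S\cap K}z_f\,Q_{(S\setminus K)\setminus N[f]}(z).
\end{equation}
Below, $Q_S$ without an argument means $Q_S(z)$.

For (b) we show by induction on $|S|$ that $Q_S\ge(1-\frac1\kappa)Q_{S-f}>0$ for $f\in S$. Deleting the neighbors of $f$ one at a time gives
\[
Q_{S-f}\ge(1-\tfrac1\kappa)^{\kappa-1}Q_{S\setminus N[f]}\ge Q_{S\setminus N[f]}/\e.
\]
Now \eqref{eq:rec} with $K=\{f\}$ completes the step.

For (c) we first show that
\begin{equation}\label{eq:mono}
\frac{Q_{A\setminus X}}{Q_A}\le\frac{Q_{B\setminus X}}{Q_B}\qquad\text{whenever }A\subseteq B\subseteq E\text{ and }X\subseteq E.
\end{equation}
We use induction on $|B|$. If $X\cap B=\emptyset$, both sides equal 1. Otherwise pick $f\in X\cap B$, and put $A'=A-f$ and $B'=B-f$. By \eqref{eq:rec},
\[
\frac{Q_B}{Q_{B'}}=1-z_f\frac{Q_{B'\setminus N[f]}}{Q_{B'}}\le1.
\]
If $f\notin A$, then $Q_A/Q_{A'}=1$. If $f\in A$, then the same formula holds for $A$, and the induction hypothesis applies to its last fraction. Either way $Q_{A'}/Q_A\le Q_{B'}/Q_B$. Multiplying this by \eqref{eq:mono} for $A',B',X$ gives \eqref{eq:mono} for $A,B,X$.

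Now let $R=E\setminus K$, and put $r_f=Q_{R\setminus N[f]}/Q_R$ for $f\in K$. Since $Q_E>0$, equation \eqref{eq:rec} gives $\sum_{f\in K}z_fr_f<1$. Hence $\sum_{f\in K}z'_fr_f<1$ with positive probability. For such an outcome and any $S$, \eqref{eq:rec} and \eqref{eq:mono} give
\[
Q_S(z')\ge Q_{S\setminus K}(z)\Bigl(1-\sum_{f\in K}z'_fr_f\Bigr)>0.
\]
\done

\subsection{Breaker's strategy}

The plan is as follows. Breaker gives more and more weight to the hyperedges in which Maker plays, but ignores moves at vertices that already carry much weight. This keeps the weights small, so Maker can fill a hyperedge only if most of its vertices come to carry much weight first. While the weight at a vertex is rising, Breaker has a chance of taking that vertex. Lemma \ref{lemm:shearer} turns these chances into a deterministic guarantee.

\pf{ of Proposition \ref{prop:count}}
Note that $0<\varepsilon\le1$. Every hyperedge $f$ has a weight $W(f)$, initially 1. The \emph{excess} of a vertex $u$ is
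\[
X(u)=\sum_{f\ni u}(W(f)-1).
\]
We call $u$ \emph{light} if $X(u)<\Delta$, and \emph{heavy} otherwise. The hyperedges through a light vertex have total weight less than $2\Delta$. A move of Maker is called light or heavy according to the status of its vertex just before the move.

After a heavy move nothing is updated, and Breaker replies arbitrarily. After a light move at $v$, the weight of every hyperedge through $v$ is multiplied by $1+\varepsilon$. Let $\delta(u)$ be the resulting increase of $X(u)$. The total weight grows by less than $2\varepsilon\Delta$, so $\sum_u\delta(u)<2\varepsilon n\Delta$. Therefore the numbers
\[
p(u)=\begin{cases}\dfrac{\delta(u)}{2\varepsilon n\Delta}&\text{if $u$ is unclaimed,}\\[1ex]0&\text{otherwise}\end{cases}
\]
have sum less than 1. Breaker now either \emph{selects} a vertex $u$ with $p(u)>0$ and claims it, or selects nothing and replies arbitrarily. We specify this choice below.

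Let $h(u)$ be the sum of the values $p(u)$ over all rounds so far. Put $h(f)=\sum_{u\in f}h(u)$, and let $c(f)$ be the number of vertices of $f$ selected so far. The proof rests on two lemmas.

\begin{lemm}\label{lemm:hazard}
However Breaker selects, a hyperedge $f$ in which he ends up with $b$ vertices ends up with $h(f)\ge\frac{n-2b}{4\varepsilon n}$.
\end{lemm}

\begin{lemm}\label{lemm:round}
Breaker can select in such a way that after every round each hyperedge $f$ satisfies $(1-\theta)^{c(f)}\exp(\theta h(f))<\e\,(n\Delta)^3$.
\end{lemm}

Since $c(f)\le b$, the two lemmas together give \eqref{eq:count}. \done

\pf{ of Lemma \ref{lemm:hazard}}
Let $j$ be the number of light moves that Maker makes in $f$. If $j\ge1$, then just before the last of them $f$ has weight $(1+\varepsilon)^{j-1}$ and passes through a light vertex. Hence
\[
(1+\varepsilon)^j<2\Delta(1+\varepsilon)\le4\Delta=(1+\varepsilon)^{n/2}.
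\]
So $j<n/2$, and Maker makes at least $n/2-b$ heavy moves in $f$.

As long as a vertex $u$ is unclaimed we have $h(u)=\frac{X(u)}{2\varepsilon n\Delta}$. Thus every vertex taken in a heavy move has $h(u)\ge\frac1{2\varepsilon n}$. Summing over these vertices proves the lemma. \done

\pf{ of Lemma \ref{lemm:round}}
For a vertex $v$, let $K_v$ be the set of hyperedges that meet some hyperedge through $v$. Let $G$ be the graph on the hyperedges of $\cF$ in which two hyperedges are adjacent if they lie in a common set $K_v$. This graph is fixed before the game, and each $K_v$ is a clique in it. A hyperedge meets at most $n\Delta$ hyperedges, itself included, and any member of $N[f]$ is reached from $f$ in three such steps. Hence $|N[f]|\le\kappa:=(n\Delta)^3$.

Define the \emph{risk} of $f$ by
\[
z_f=\frac1{\e\kappa}\,(1-\theta)^{c(f)}\exp(\theta h(f)).
\]
By Lemma \ref{lemm:shearer}(a) it is enough to keep $z$ admissible. It is admissible at the start by Lemma \ref{lemm:shearer}(b), and a round with a heavy move does not change it.

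Consider a light move at $v$, made when $z$ is admissible. Imagine that Breaker selects each $u$ with probability $p(u)$, and nothing with the remaining probability. Let $z'$ be the resulting risk vector, and put $p(f)=\sum_{u\in f}p(u)$. Then $h(f)$ grows by $p(f)$, while $c(f)$ grows by 1 with probability $p(f)$ and is otherwise unchanged. So
\[
\mathbb{E}\,z'_f=z_f\,(1-\theta p(f))\exp(\theta p(f))\le z_f.
\]
A vertex $u$ with $p(u)>0$ shares a hyperedge with $v$. Therefore $z'_f=z_f$ for $f\notin K_v$. By Lemma \ref{lemm:shearer}(c) some outcome keeps the risk vector admissible, and Breaker chooses such an outcome. \done

The square root in Theorem \ref{theo:main} arises because $\ln\Delta$ is paid twice. Lemma \ref{lemm:hazard} supplies $h(f)$ of order $n/\ln\Delta$, and Lemma \ref{lemm:round} requires $h(f)$ of order $\ln\Delta$.

\begin{rem}
Fix $\Delta$, let $n\to\infty$ and take $\theta=n^{-1/2}$. Then $\varepsilon n\to2\ln(4\Delta)$, and \eqref{eq:count} gives
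\[
b\ge(1-o(1))\,\frac{n}{8\ln(4\Delta)+2}.
\]
For large $\Delta$ this improves the share $\frac1{\Delta+1}$ obtained in \cite{CCY}, where $\Delta$ appears as the rank of the dual hypergraph.
\end{rem}

\section{Exponential Degree on Boards of Doubly Exponential Size}

\pf{ of Theorem \ref{theo:size}}
Since $\frac56+\frac17<1$, we may apply the following proposition with $\Gamma=n2^{n/6}$ and $s=\lceil2^{n/7}\rceil$.

\begin{prop}\label{prop:size}
Let $s$ be a positive integer. Let $\cF$ be $n$-uniform with at most $2^s$ hyperedges, each of which meets at most $\Gamma$ hyperedges, itself included. If $32s\Gamma^5\le2^n$, then Breaker wins on $\cF$.
\end{prop}
\done

We use the argument of Erd\H{o}s and Selfridge \cite{ES} in a form that tolerates growing families. Consider a family of vertex sets with nonnegative weights. The weight of a vertex is the total weight of the sets containing it. The \emph{potential} of the family is its total weight plus the largest weight of an unclaimed vertex (zero if there is none). The potential of a union of families is at most the sum of their potentials. It does not increase when weights decrease, sets shrink, or vertices cease to be unclaimed.

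\begin{obse}\label{obse:es}
Suppose that in some round the sets containing Maker's vertex double their weight, and then some sets shrink. Suppose that Breaker takes an unclaimed vertex of largest weight, and the sets containing it get weight zero. Then the total weight after the doubling, and the potential after the round, are both at most the potential before the round.
\end{obse}
\pf{}
The doubling adds the weight of Maker's vertex to the total. If Breaker's vertex has weight $w$, his move lowers the total by $w$ and leaves no unclaimed vertex of weight above $w$. \done

\pf{ of Proposition \ref{prop:size}}
Let $t=\lceil\log(8\Gamma^3)\rceil$, so that $2^t<16\Gamma^3$ and $t<n$. A move of Maker is \emph{small} if its vertex lies in a hyperedge that is already dangerous, and \emph{big} otherwise. A hyperedge becomes \emph{dangerous}, and stays so, when it receives its $t$-th big move while containing no vertex of Breaker. Distances between hyperedges are measured in the intersection graph. A \emph{cluster} is a component of the graph that joins dangerous hyperedges at distance at most 2.

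\medskip\noindent\textbf{Replies to big moves.}
A \emph{web} is a set of $s$ pairwise disjoint hyperedges that is connected when hyperedges at distance at most 3 are joined. There are at most $4^{s-1}$ rooted plane trees with $s$ nodes, so there are at most $2^s(4\Gamma^3)^{s-1}$ webs.

To each web we attach the union of its non-dangerous members. This set has weight 0 if it contains a vertex of Breaker. Otherwise it has weight $2^j$, where $j$ is the number of big moves made in members of the web. A zero weight stays zero, since a non-dangerous hyperedge with a vertex of Breaker never becomes dangerous.

Breaker answers each big move as in Observation \ref{obse:es} for this family. Rounds with a small move do not increase its potential. So the total weight never exceeds twice the number of webs, which is less than $(8\Gamma^3)^s\le2^{ts}$. Hence no web ever consists of dangerous hyperedges only.

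It follows that every cluster $C$ has fewer than $s\Gamma$ members. Otherwise we could build a web inside $C$ greedily, starting from any member. Fewer than $s$ chosen hyperedges meet fewer than $|C|$ hyperedges, so some member of $C$ is disjoint from all of them. On a path in $C$ leading from a chosen hyperedge to such a member, the first such member is within distance 3 of a chosen one, and we add it.

\medskip\noindent\textbf{Replies to small moves.}
For a cluster $C$, let $\cA_C$ be the family of hyperedges that meet a member of $C$. These families are pairwise disjoint, and $|\cA_C|<s\Gamma^2$. Give a hyperedge weight 0 if it contains a vertex of Breaker, and otherwise weight $2^j$, where $j$ is the number of small moves made in it. All hyperedges through the vertex of a small move lie in a single family $\cA_C$. Breaker answers the move as in Observation \ref{obse:es} for that family.

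We claim that after every round each $\cA_C$ has potential at most $2|\cA_C|$. Rounds with a small move preserve this. After a round with a big move, each family is a disjoint union of former families and of single hyperedges that belonged to no family. Such a hyperedge has received no small move, so on its own it has potential at most 2. This proves the claim.

Finally, suppose that Maker fills a hyperedge $f$. It receives at most $t$ big moves, and hence at least $n-t$ small ones. Right after the last of these, Observation \ref{obse:es} and the claim give $2^{n-t}<2s\Gamma^2$. Thus $2^n<32s\Gamma^5$, contrary to our assumption. \done

\end{document}
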